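\documentclass[a4paper]{amsart}
\usepackage{amssymb, mathrsfs, fullpage, enumerate}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Lalg}{L_p^{\mathrm{alg}}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
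\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}

\title{The main conjecture for the symmetric square of a modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the cyclotomic main conjecture for every Dirichlet twist of the symmetric square of a non-CM newform at a good ordinary prime $p \ge 5$, provided that the residual representation is absolutely irreducible and not induced from a real quadratic field. With no residual hypothesis, we prove one divisibility up to powers of $p$.
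\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $f$ be a cuspidal newform without complex multiplication, of weight $k \ge 2$, level $N$ and character $\varepsilon$. Let $p \ge 5$ be a prime not dividing $N$ at which $f$ is ordinary, and let $\bar\rho$ be the residual representation. Let $\psi$ be a Dirichlet character of conductor prime to $p$. The twist $\Sym^2 f \otimes \psi$ has an analytic $p$-adic $L$-function $L_p(\Sym^2 f \otimes \psi)$, which interpolates its critical values. It also has an algebraic one, $\Lalg(\Sym^2 f \otimes \psi)$, the characteristic series of a Selmer group over $\QQ(\mu_{p^\infty})$. The main conjecture predicts that
\begin{equation}\label{eq:MC}
 \big(\Lalg(\Sym^2 f \otimes \psi)\big) = \big(d \cdot L_p(\Sym^2 f \otimes \psi)\big)
\end{equation}
as ideals of the Iwasawa algebra $\Lambda_\cO = \cO[[\Zp^\times]]$, where $d$ generates the congruence ideal of $f$. For elliptic curves it goes back to Coates and Schmidt \cite{CS}. The form \eqref{eq:MC} is that of Loeffler and Zerbes \cite[Conjecture 3.5.3]{LZ}.

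The main theorem of \cite{LZ} (Theorem 5.4.2 there) is an upper bound for the Selmer group on half of weight space. It exceeds the conjectured bound by some bad Euler factors and by a Kubota--Leopoldt $p$-adic $L$-function. Among its hypotheses are that $p \ge 7$, that the coefficient field is $\Qp$, that the Galois image contains $\SL_2(\Zp)$, that $\varepsilon\psi(p) \ne 1$, and that $(\varepsilon\psi)^2$ is non-trivial modulo $p$.

For the untwisted adjoint representation over the cyclotomic $\Zp$-extension, the same authors later obtained the expected upper bound up to a power of $p$, assuming large image \cite{LZ2}. As reported there, Sangiovanni Vincentelli and Skinner have announced another Euler system for the adjoint, and Urban \cite{Urb} has announced a lower bound using Eisenstein congruences on $\mathrm{GSp}_4$. A divisibility for Hida families is proved by Kundu, Ray and Vigni \cite{KRV}.

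\subsection{Our results}

Consider the following hypothesis.
\begin{itemize}
 \item[(H)] $\bar\rho$ is absolutely irreducible, and is not induced from a real quadratic field.
\end{itemize}
For given $f$, it holds at all but finitely many primes.

\begin{lettertheorem}[\S\ref{ss:end}]\label{thm:A}
 Assume {\upshape (H)}. Then the main conjecture \eqref{eq:MC} holds for every $\psi$.
\end{lettertheorem}

The equality is integral, concerns the primitive $L$-function, and holds on every component of weight space. The level and the coefficient field are arbitrary. The character $\varepsilon\psi$ may be trivial or quadratic, and exceptional zeros are allowed. The representation $\bar\rho$ need not be $p$-distinguished or have large image; for instance, $f$ may be congruent to a CM form.

When (H) fails we do not prove equality, but we do have the following.

\begin{lettertheorem}[\S\ref{ss:junk}]\label{thm:B}
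 For every $f$, $p$ and $\psi$ as above, with no hypothesis on $\bar\rho$, the element $\Lalg(\Sym^2 f \otimes \psi)$ divides $L_p(\Sym^2 f \otimes \psi)$ in $\Lambda_\cO[1/p]$.
\end{lettertheorem}

\subsection{The method and its sources}

For the upper bound we use the Beilinson--Flach classes of \cite{KLZ} for $f \otimes g$, where $g$ has a different weight and tends $p$-adically to $f \otimes \psi$. In the limit the Kubota--Leopoldt function occurs on both sides, by the theorems of Dasgupta \cite{Das} and Mazur--Wiles \cite{MW}, and cancels. The usual Euler system machinery \cite{Rub} does not cover all these pairs. We use instead Bockstein maps in tame abelian extensions, controlled by commutators. At the prime of $\Lambda_\cO$ above $p$ this technique is due to Fan and Wan, following a manuscript of OpenAI. Xu \cite{Xu} gives its history, and develops it for residually irreducible representations. We need it at the other height one primes, with a local condition at $p$, and in one residually reducible case, so we give full proofs. Our passage to the limit over auxiliary primes is a form of Taylor--Wiles patching, which was applied to Euler systems in \cite{Swe}.

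To turn the divisibilities into equalities we imitate the classical use of the class number formula. The role of the class number is played by the congruence number of the base change of $f$ to the layers of the cyclotomic $\Zp$-extension of a real abelian field. The relation between such congruences and twisted adjoint $L$-values has been studied in \cite{DHI, Hid06, TU}. Its main difficulty is a comparison of periods, which we reduce to the simultaneous non-vanishing modulo $p$ of finitely many twisted $L$-values of $f$. We prove this non-vanishing using characters of $3$-power conductor. The trace argument involved is that of Washington and Sinnott; for earlier work with modular symbols see \cite{AS, KS}.

\subsection{Organisation of the paper}

Section \ref{s:L} introduces the two sides of \eqref{eq:MC}, and \S\ref{s:ES} collects what we need about periods and Beilinson--Flach classes. The upper bounds are proved in \S\ref{s:upper}. Section \ref{s:modp} contains the non-vanishing modulo $p$, and \S\ref{s:lower} the lower bound.

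\section{L-functions and Selmer groups}\label{s:L}

\subsection{Notation}

Fix an isomorphism $\CC \cong \overline{\QQ}_p$. Let $E/\Qp$ be a finite extension, enlarged when convenient, with integers $\cO$, uniformiser $\varpi$ and residue field $\bk$. Let $v$ be the valuation on $\CC \cong \overline{\QQ}_p$ with $v(\varpi) = 1$, and write $a \sim b$ if $v(a) = v(b)$. Characters of $\Zp^\times$ are written additively, as in \cite{LZ}. A \emph{component} is a local factor $\Lambda$ of $\Lambda_\cO$. It is \emph{even} if its characters $x$ satisfy $x(-1) = \psi(-1)$, and \emph{odd} otherwise.

For an ordinary newform $g$ of level prime to $p$, let $T_g$ be a stable lattice in the representation on which arithmetic Frobenius has trace $a_\ell(g)$. It has a $G_{\Qp}$-stable line $\sF^+T_g$ with unramified quotient $\sF^-T_g$, on which Frobenius acts by the unit root $\alpha_g$. Let $\alpha = \alpha_f$ and $\beta$ be the two roots for $f$. Put
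\[ T = \Sym^2 T_f(1+\psi), \qquad T' = \textstyle\bigwedge^2 T_f(1+\psi), \]
and let $\sF^2T \subset \sF^1T$ be the induced submodules of ranks 1 and 2. For $\chi$ of finite order we have
\begin{equation}\label{eq:ad}
 T(-k-\chi) = \ad^0 T_f \otimes \varepsilon\psi\chi^{-1},
\end{equation}
and $k + \chi$ lies in an even component exactly when $\varepsilon\psi\chi^{-1}$ is even.

\subsection{P-adic L-functions}

We normalise $L_p(\Sym^2 f \otimes \psi)$ as in \cite[Theorem 2.3.2]{LZ}, using the Petersson norm $\langle f, f\rangle$ on $\Gamma_1(N)$. We use the following known facts.

\begin{enumerate}[(L1)]
 \item If $\chi$ has conductor $p^r$ with $r \ge 2$, and $k + \chi$ lies in an even component, then
 \[ L_p(\Sym^2 f \otimes \psi)(k+\chi) \sim p^{rk}\, \frac{\Gamma(k)\, L(\Sym^2 f \otimes \psi\chi^{-1}, k)}{\pi^{k+1} \langle f, f \rangle}. \]
 The complex $L$-value at $k$ is non-zero for every Dirichlet twist \cite[\S 2]{LZ}.

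 \item The functions $L_p(\Sym^2 f \otimes \psi)(x)$ and $L_p(\Sym^2 f \otimes \psi^{-1}\varepsilon^{-2})(2k-1-x)$ differ by a unit of $\Lambda_\cO$, coming from the local constants away from $p$ \cite[\S 10]{Das}. This symmetry interchanges even and odd components.

 \item Let $L_p(f,g) \in \Lambda_\cO[1/p]$ be Hida's $p$-adic Rankin--Selberg $L$-function with period $\langle f, f\rangle$. It is $(1 - \frac\beta\alpha)(1 - \frac{\beta}{p\alpha})$ times a specialisation of the function of \cite[\S 7.7]{KLZ}, and is continuous in $g$ along a Hida family. Its Euler factor at $q$ is formed from the tensor product of the inertia invariants for $f$ and for $g$, and so divides the true Euler factor.

 \item (Dasgupta; see \cite{Das} and \cite[\S 2.4]{LZ}.) If $g$ is the newform attached to $f \otimes \psi$, then up to a unit
 \[ L_p(f,g)(x) = R(x) \cdot L_p(\Sym^2 f \otimes \psi)(x) \cdot L_p(\varepsilon\psi, x-k+1). \]
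 Here $R$ is the product of the factors $1 - \gamma q^{-x}$ of the true Euler factors which are omitted in (L3). The last term is the Kubota--Leopoldt function, defined on odd components by its functional equation.
\end{enumerate}

\subsection{Selmer complexes}

Let $\Sigma \not\ni p$ be a finite set of primes containing 3 and all the other primes at which the objects under discussion ramify. Let $S = \Sigma \cup \{p\}$, and let $G_S$ be the Galois group of the maximal extension of $\QQ$ unramified outside $S$ and $\infty$. A superscript $\Sigma$ on an $L$-function means that the Euler factors at $\Sigma$ are removed.

Fix a component $\Lambda$. For an $\cO[G_S]$-lattice $U$ put $\bU = U \otimes \Lambda$, with Galois acting on $\Lambda$ by the inverse of the tautological character. For a saturated $G_{\Qp}$-stable submodule $U^+$ put
\[ C^\Sigma(U,U^+) = \operatorname{Cone}\big( R\Gamma(G_S, \bU) \to R\Gamma(\Qp, \bU/\bU^+) \big)[-1]. \]
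Let $C(U,U^+)$ be the Selmer complex which has, in addition, the unramified condition $R\Gamma(G_{\QQ_q}/I_q, \bU^{I_q})$ at each $q \in \Sigma$. These complexes are perfect and commute with change of coefficients. For this and for their duality theory, see \cite{Nek}.

For a perfect complex $C$ with torsion cohomology, write $\det C = \prod_i \Char_\Lambda H^i(C)^{(-1)^i}$. Then
\[ \det C^\Sigma(U,U^+) = \det C(U,U^+) \cdot \prod_{q \in \Sigma} E_q(U), \qquad E_q(U) = \Char_\Lambda H^2(\QQ_q, \bU). \]
The ideal $E_q(U)$ is generated by the Euler factor $\det\big(1 - q^{-x}\Frob_q \mid U(-1)_{I_q}[1/p]\big)$.

Let $\cA = \ad^0 T_f \otimes E/\cO$, filtered by means of \eqref{eq:ad}. For a totally real abelian field $F$ unramified outside $S$, put
\[ \Sel(F) = \ker\Big( H^1(G_{F,S}, \cA) \to \bigoplus_{w \mid p} H^1(I_w, \cA/\sF^2\cA) \Big). \]

\begin{proposition}[Newton--Thorne]\label{prop:NT}
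 If $[F:\QQ]$ is finite, then so is $\Sel(F)$.
\end{proposition}

\begin{proof}
 A class in the analogous group with $E$-coefficients is de Rham at $w \mid p$, since on inertia it comes from the subrepresentation $E(k-1)$. The local components of the base change of $f$ are generic, so $H^1_{\mathrm g} = H^1_{\mathrm f}$ at all places \cite[\S 1]{NT}. The Bloch--Kato Selmer group of the adjoint of a non-CM Hilbert modular form is zero by \cite[Theorem B]{NT}.
\end{proof}

\subsection{The algebraic p-adic L-function}

Let $i = 2$ on even components and $i = 1$ on odd ones, and define
\[ \Lalg(\Sym^2 f \otimes \psi) = \det C(T, \sF^iT). \]
By Poitou--Tate duality, this is the characteristic ideal of the dual of the Greenberg Selmer group used in \cite[\S 3.5]{LZ}, multiplied by $\Char H^2(\Qp, \sF^i\bT)$. The latter factor is trivial unless $i = 1$ and $\varepsilon\psi(p) = 1$. In that case, which is set aside in \cite{LZ}, it accounts for the exceptional zero at $k-1$.

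\begin{proposition}\label{prop:alg}\mbox{}
 \begin{enumerate}[(i)]
  \item The complex $C(T,\sF^iT)$ has torsion cohomology, and $\Lalg$ satisfies the functional equation in {\upshape (L2)}.
  \item If $g$ is the newform attached to $f \otimes \psi$, then up to a power of $\varpi$
  \[ \det C\big(T_f \otimes T_g(1), \sF^+T_f \otimes T_g(1)\big) = \Lalg(\Sym^2 f \otimes \psi) \cdot L_p(\varepsilon\psi, x-k+1). \]
 \end{enumerate}
\end{proposition}

\begin{proof}
 On an even component, specialise $C^\Sigma(T,\sF^2T)$ at $k + \chi$ with $\chi$ wildly ramified. The result has Euler characteristic zero, and has no $H^0$ or $H^3$. Its $H^1$ vanishes by Proposition \ref{prop:NT}. So it is acyclic, and the cohomology over $\Lambda$ is torsion.

 For any $U$, the complex $C^\Sigma(U^*(1), (U^+)^\perp)$ is dual to the fibre of $C^\Sigma(U,U^+) \to \bigoplus_{q \in \Sigma} R\Gamma(\QQ_q,\bU)$. Local duality gives $\det R\Gamma(\QQ_q, \bU) = E_q(U)/E_q(U^*(1))$. In both statements the involution $x \mapsto -x$ is understood. Hence $\det C(U,U^+)$ is invariant under duality. As $T(-x)^*(1)$ is $\Sym^2T_f(1 + \psi^{-1}\varepsilon^{-2})(x+1-2k)$, this proves (i).

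 For (ii), invert $p$, so that $T_f \otimes T_g(1) = T \oplus T'$. The submodule $\sF^+T_f \otimes T_g(1)$ meets $T$ in $\sF^2T$ and maps onto $T'$. It meets $T'$ in zero and maps onto $\sF^1T$. So our complex is an extension of $C(T',T')$ by $C(T,\sF^2T)$, and also of $C(T,\sF^1T)$ by $C(T',0)$. On an even component, $\det C(T',T')$ is generated by $L_p(\varepsilon\psi, x-k+1)$, by the main conjecture over $\QQ$ \cite{MW}. On an odd component the same holds for $\det C(T',0)$, by duality.
\end{proof}

\section{The Euler system}\label{s:ES}

\subsection{Lattices and periods}\label{ss:periods}

In this subsection all residual representations are absolutely irreducible, so $T_g$ is unique up to scaling. Let $\bh$ be the local factor, belonging to the ordinary stabilisation of $g$, of the Hecke algebra of level $\Gamma_1(N_gp)$ in the weight of $g$. Let $M$ be the corresponding factor of the integral \'etale cohomology of the modular curve, normalised as in \cite{KLZ}. By a theorem of Ohta \cite[\S 7.2]{KLZ}, $M$ has a saturated submodule $\sF^+M$ which induces the ordinary filtration and is free of rank one over $\bh$. Let $e \in \bh[1/p]$ be the idempotent of $g$, and define $d_g$ by $\bh \cap Ee = \cO d_g e$. We take $T_g = eM$.

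\begin{lemma}\label{lem:lattice}
 We have $M \cap eM = d_g T_g$ and $e\sF^+M = \sF^+T_g$.
\end{lemma}

\begin{proof}
 We have $M \cap eM = \varpi^cT_g$ for some $c$, and $\varpi^c \mid d_g$ because $d_ge \in \bh$. Intersecting with $\sF^+M[1/p]$ and using freeness gives $\varpi^c \sF^+T_g = d_g\, e\sF^+M \subseteq d_g \sF^+T_g$. Both claims follow.
\end{proof}

The number $d = d_f/(1 - \frac{\beta}{p\alpha})$ generates the congruence ideal of $f$ at level $N$. For $k > 2$ this holds because the ordinary Hecke algebras of levels $N$ and $Np$ have the same local factor at $f$. For $k = 2$ it is \cite[Proposition 2.4]{Wil95}.

Let $H$ be the localisation, at the stabilisation $f_\alpha$, of the module of modular symbols on $\Gamma_1(Np)$ with values in the $\cO$-dual of the homogeneous polynomials $P(X,Y)$ of degree $k-2$. Let $\delta^\pm$ generate the two sign eigenspaces of $H \cap eH$, and define periods $\Omega^\pm$ by
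\[ \int_D f_\alpha(z) P(z,1)\,dz = \Omega^+\delta^+(D)(P) + \Omega^-\delta^-(D)(P). \]

\begin{lemma}\label{lem:period}
 We have $v(\Omega^+\Omega^-) \le v(\langle f,f\rangle/d)$.
\end{lemma}

\begin{proof}
 By Poincar\'e duality $H$ is the $\cO$-dual of $M$; the distinction between symmetric powers and symmetric tensors disappears on ordinary parts. So Lemma \ref{lem:lattice} gives $H \cap eH = d_f\, eH$. Pair the coefficients by evaluating on $(XY' - X'Y)^{k-2}$, and twist the cup product by $\smat{0}{-1}{Np}{0}$. This gives an $\cO$-valued pairing $[\ ,\ ]$ on $H$ for which the Hecke operators are self-adjoint. Writing $\delta^- = d_f ey$ with $y \in H$, we get $[\delta^+,\delta^-] = d_f[\delta^+,y] \in d_f\cO$. On the other hand, the standard formula for the Petersson product of a $p$-stabilisation \cite[\S 9]{Hid85} gives
 \[ \Omega^+\Omega^-[\delta^+,\delta^-] \sim (1 - \tfrac\beta\alpha)(1 - \tfrac{\beta}{p\alpha})\langle f,f\rangle, \]
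 and $1 - \frac\beta\alpha$ is a unit.
\end{proof}

\subsection{Beilinson--Flach classes}\label{ss:BF}

Let $g$ be any ordinary newform of weight at least 2 and level prime to $p$. Put
\[ U = T_f \otimes T_g(1), \qquad U^{++} = \sF^+T_f \otimes T_g(1), \qquad U^+ = U^{++} + T_f \otimes \sF^+T_g(1), \]
using the lattices generated by \'etale cohomology. Let $m$ be squarefree and prime to $pNN_g$, and let $c > 1$ be prime to $6pmNN_g$. Kings, Loeffler and Zerbes construct classes ${}_cz_m \in H^1_{\mathrm{Iw}}(\QQ(\mu_{mp^\infty}), U)$ with the following properties \cite[Theorems A and B, and \S\S 5, 8, 10]{KLZ}.

\begin{enumerate}[(E1)]
 \item The localisation of ${}_cz_m$ at $p$ comes from $U^+$.
 \item The corestriction of ${}_cz_m$ to $\QQ(\mu_{p^\infty})$ is a unit times $\prod_{\ell \mid m} P_\ell \cdot {}_cz_1$, where $P_\ell \in \Lambda$ is congruent to $\det(1 - \Frob_\ell \mid \bU)$ modulo $\ell - 1$.
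 \item We have $\vartheta_{c'} \cdot {}_cz_m = \vartheta_c \cdot {}_{c'}z_m$. Here $\vartheta_c = c^2 - \nu(c)[c]^2$, where $[c]$ is the class of $c$ in $(\ZZ/mp^\infty)^\times$ and $\nu$ is a fixed continuous character of $\Zp^\times \times (\ZZ/NN_g)^\times$.
 \item Let $\loc$ denote localisation at $p$ followed by projection to $U^+/U^{++}$. There is a $\Lambda$-linear map $\Col: H^1(\Qp, \bU^+/\bU^{++}) \to \operatorname{Frac}\Lambda$ with $\Col(\loc {}_cz_1) = \vartheta_c L_p(f,g)$. If $f$ and $g$ have different weights, it takes values in $\Lambda[1/p]$. If their residual representations are absolutely irreducible, it takes values in $d^{-1}\Lambda_{(\varpi)}$.
\end{enumerate}

We comment on the last assertion. Up to a unit and the factor in (L3), $\Col$ is Perrin-Riou's logarithm followed by pairing with the classes $\eta \otimes \omega$ of \cite[Proposition 10.1.1]{KLZ}. The logarithm is integral at $(\varpi)$. The class $\eta$ has denominator at most $d_f$ on $\sF^-M$, which maps onto $\sF^-T_f$. The class $\omega$ is integral on $\sF^+M$, which maps onto $\sF^+T_g$ by Lemma \ref{lem:lattice}.

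\section{Bounding the Selmer group from above}\label{s:upper}

\subsection{Setup}

Let $P$ be a height one prime of a component $\Lambda$, with residue field $\kappa$. We treat two cases together.

\medskip\noindent\textbf{Case I.} Here $P \ne (\varpi)$, and $g$ is a non-CM ordinary newform of weight greater than $k$. We take $U^{++} \subset U^+ \subset U$ and ${}_cz_m$ as in \S\ref{ss:BF}, and put $a = 0$.

\medskip\noindent\textbf{Case II.} Here $P = (\varpi)$, the component is even, and (H) holds. We take $g$ attached to $f \otimes \psi$, and project the classes ${}_cz_m$ from $T \oplus T'$ to $T$. Let $a \ge 0$ be the largest integer for which some primitive vector $e \in \sF^1T$ spans a $G_\QQ$-stable line modulo $\varpi^a$; it is finite since $T[1/p]$ is irreducible. Put
\[ U = T + \cO\varpi^{-a}e, \qquad U^{++} = \sF^2U, \qquad U^+ = \sF^1U, \]
and regard the classes as having values in $U$.

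\medskip
In both cases put $W = \bU \otimes \kappa$ and $W' = W^*(1)$, and write $C^\bullet = C(U,U^\bullet)$ for $\bullet \in \{+, ++\}$.

If $T/\varpi$ is absolutely irreducible in Case II, then $U = T$. Otherwise (H) implies that $\bar\rho$ is induced from exactly one quadratic field, which is imaginary. Then $T/\varpi$ is the sum of an absolutely irreducible plane and a line, and the line is anisotropic for the trace form. If $a > 0$, then $e$ reduces into this line, so that $T = \cO e \oplus e^\perp$ and $\sF^1T = \cO e \oplus \sF^2T$. Consequently
\begin{equation}\label{eq:U}
 \sF^2U = \sF^2T, \qquad \sF^1T/\sF^2T = \varpi^a\,(U^+/U^{++}).
\end{equation}
In this reducible case there is an exact sequence $0 \to W_2 \to W \to W_1 \to 0$, with $W_2$ absolutely irreducible of dimension 2 and $W_1$ an odd character. We note two further facts.
\begin{enumerate}[(R1)]
 \item $W^+$ contains no $G_\QQ$-stable line. For $a = 0$ this is the definition of $a$. For $a > 0$, such a line would come from a vector $\varpi^{-a}e + u$ with $u \in e^\perp \cap \sF^1T$, and $e + \varpi^au$ would span a stable line modulo $\varpi^{a+1}$.
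 \item $H^1(G_S, W_1^*(1)) = 0$, and $R\Gamma(G_S,W_1) \to R\Gamma(\Qp,W_1)$ is an isomorphism. The first statement is the theorem of Ferrero and Washington \cite{FW}, and the second follows by duality.
\end{enumerate}

For $1 \le n \le \infty$, let $H_n \subset G_S$ be the subgroup fixing $\mu_{p^n}$ and the $p^n$-th roots of the primes in $S$. Let $G_L \subset G_S$ be the subgroup acting trivially on $W$ and on $\mu_{p^\infty}$.

\begin{lemma}\label{lem:W}\mbox{}
 \begin{enumerate}[(i)]
  \item The groups $H^0(\Qp,-)$ and $H^2(\Qp,-)$ vanish on all $G_{\Qp}$-subquotients of $W$.
  \item The modules $W$ and $W'$ have no common constituent. In Case I they are absolutely irreducible.
  \item Restriction to $G_L$ is injective on $H^1(G_S,-)$ for all subquotients of $W$ and $W'$.
  \item Let $n = \infty$ in Case I, and $n < \infty$ in Case II. Some $\tau \in H_n$ has no non-zero fixed vector on $W$ or $W'$.
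 \end{enumerate}
\end{lemma}

\begin{proof}
 In Case II, take an element which acts trivially on $U/\varpi$ and $\mu_p$, but not on $\mu_{p^\infty}$. It is central in $G_S/G_L$, and acts on $W$ and $W'$ by mutually inverse scalars of infinite order. Such elements exist in $H_n$ and in every decomposition group at a finite prime. All four statements follow.

 In Case I, (i) holds because neither $\alpha_f\alpha_g$ nor $\alpha_f/\alpha_g$ is a root of unity. After inverting $p$, the representations $\ad^0T_f$ and $\ad^0T_g$ are irreducible. They are not twists of one another, by their Hodge--Tate weights. So the only character occurring in $\operatorname{End}(W)$ is the trivial one, and it occurs once. As $W$ is semisimple and $W'$ is its twist by an odd character, (ii) follows. The Lie algebra of $G_S/G_L$ is reductive, and acts on $W$ and $W'$ semisimply and without invariants. So its $H^1$ vanishes, and Lazard's comparison theorem gives (iii).

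 Finally, the closed second derived subgroup of $G_S$ lies in $H_\infty$. On it we have $\det(1 - \tau \mid W) = (\operatorname{tr}(\tau \mid T_f) - \operatorname{tr}(\tau \mid T_g))^2$. If this vanished identically, the representations of $f$ and $g$ would have isomorphic, absolutely irreducible restrictions to a normal subgroup. They would then be twists of one another. This proves (iv).
\end{proof}

By (i) and global duality, $C^\bullet \otimes \kappa$ has cohomology only in degrees 1 and 2. Its $H^1$ is the usual Selmer group $\Sel^\bullet \subset H^1(G_S,W)$. Its $H^2$ is dual to the Selmer group ${\Sel'}^{\bullet} \subset H^1(G_S,W')$ with the orthogonal local conditions. (In Case II the local complexes at $\Sigma$ are acyclic over $\kappa$.) Complex conjugation has a 2-dimensional $(-1)$-eigenspace on $W$, so the Euler characteristic formula gives
\[ \dim \Sel^+ = \dim {\Sel'}^+ + 1, \qquad \dim \Sel^{++} = \dim {\Sel'}^{++}. \]

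\subsection{Choosing auxiliary primes}

Let $s$ and $s'$ be cocycles representing classes in $\Sel^\bullet$ and ${\Sel'}^\bullet$. Their cup product is locally trivial everywhere, so $s \cup s' = \partial\Upsilon$ for a continuous cochain $\Upsilon: G_S \to \kappa(1)$. Fix a generator of $\Zp(1)$. For $\sigma$ with no fixed vector on $W$ or $W'$, put
\[ \Xi(\sigma)(s,s') = \Upsilon(\sigma) - \big\langle (\sigma-1)^{-1}s(\sigma),\, s'(\sigma) \big\rangle \in \kappa. \]
We make these choices for bases $(s_i)$ and $(s'_j)$, and extend bilinearly. Thus $\Xi(\sigma)$ is a bilinear form on $\Sel^\bullet \times {\Sel'}^\bullet$ which depends continuously on $\sigma$.

\begin{lemma}\label{lem:span}
 Let $n$ be as in Lemma \ref{lem:W}(iv). The forms $\Xi(\sigma)$ with $\sigma \in H_n$ span the space of all bilinear forms.
\end{lemma}

\begin{proof}
 Take $\tau$ as in that lemma, and $\sigma, \sigma' \in G_L$. The commutator $[\sigma,\sigma']$ lies in $H_\infty$, and the equation $\partial\Upsilon = s \cup s'$ gives
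 \[ \big(\Xi(\tau[\sigma,\sigma']) - \Xi(\tau)\big)(s,s') = \langle s(\sigma'), s'(\sigma)\rangle - \langle s(\sigma), s'(\sigma')\rangle. \]
 Suppose that $\sum_{j=1}^b \Xi(\cdot)(s^{(j)}, s'_j)$ vanishes on $H_n$, for some elements $s^{(j)}$ of $\Sel^\bullet$. We must show that they are all zero.

 The values of $((s^{(j)})_j, (s'_j)_j)$ on $G_L$ span a $G_S$-submodule of $W^b \oplus W'^b$. By Lemma \ref{lem:W}(ii) it has the form $Z \oplus Z'$ with $Z \subset W^b$ and $Z' \subset W'^b$. By the displayed formula and bilinearity, $Z$ is orthogonal to $Z'$.

 If $W$ is absolutely irreducible, then $Z' = W'^b$, because the $s'_j$ remain linearly independent on $G_L$ by Lemma \ref{lem:W}(iii). So $Z = 0$, and the $s^{(j)}$ vanish.

 In the reducible case, the $s'_j$ remain independent in $H^1(G_S, W_2^*(1))$ by (R2). So $Z'$ maps onto $W_2^*(1)^b$, and $Z \cap W_2^b = 0$. Thus $Z$ is a sum of copies of $W_1$, and each non-zero $s^{(j)}$ comes from a line in $W$ isomorphic to $W_1$. By (R1) this line maps isomorphically to $W/W^+$. The resulting class in $H^1(G_S,W_1)$ is therefore trivial at $p$, and so is zero by (R2).
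\end{proof}

Let $Q = (\ell_1,\dots,\ell_r)$ be distinct primes outside $S$, not dividing $c$, with Frobenius elements $\sigma_i \in H_n$ having no fixed vectors on $W$ or $W'$. There is a surjective character $\lambda_i: G_\QQ \to \ZZ/p^n$ of conductor $\ell_i$, and it is trivial on $G_{\QQ_q}$ for all $q \in S$. We normalise it so that its local Tate pairing at $\ell_i$ with an unramified class in $H^1(\QQ_{\ell_i}, \ZZ/p^n(1))$ is the value of that class at $\sigma_i$. Put
\[ \Lambda_Q = \Lambda[X_1,\dots,X_r]/\big((1+X_i)^{p^n} - 1\big)_i . \]
Let $C_Q^\bullet$ be the Selmer complex of $\bU \otimes \Lambda_Q$ twisted by $\prod_i (1+X_i)^{\lambda_i}$, with the same conditions at $S$ as before and no condition at $Q$.

By Shapiro's lemma and (E1), the class ${}_cz_{\ell_1\cdots\ell_r}$ gives a class ${}_cz_Q \in H^1(C_Q^+)$. The conditions at $\Sigma$ are automatic for classes over the cyclotomic tower. Moreover $H^1(C_Q^+)$ injects into global cohomology, so (E2) and (E3) hold for these classes. There is an inflation map $C^\bullet \to C_Q^\bullet/(X_1,\dots,X_r)$, whose cone is
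\begin{equation}\label{eq:cone}
 \bigoplus_i \big[\, \bU(-1) \xrightarrow{\ \sigma_i - 1\ } \bU(-1) \,\big].
\end{equation}

Let $\fo$ be the ring of integers of a finite extension of $\kappa$, and let $s$, $s'$ be Selmer cocycles over that extension. After scaling, we may suppose that $s$, $s'$, $\Upsilon$, $(\sigma_i-1)^{-1}s(\sigma_i)$ and $(\sigma_i-1)^{-1}s'(\sigma_i)$ are $\fo$-integral, and that the local conditions hold integrally. One scaling works for all $\sigma_i$ in a given compact set.

\begin{lemma}\label{lem:recip}
 Let $\fa \subset \fo$ be a non-zero ideal containing $p^n$, and let $t \in \fo^r$. Map $\Lambda_Q$ to the dual numbers $(\fo/\fa)[\epsilon]$ by $X_i \mapsto t_i\epsilon$. If $s \bmod \fa$ lifts to $H^1(C_Q^\bullet \otimes (\fo/\fa)[\epsilon])$, then $\sum_i t_i\, \Xi(\sigma_i)(s,s') \in \fa$.
\end{lemma}

\begin{proof}
 Put $\lambda = \sum t_i\lambda_i$, and write the lift as $s + \epsilon u$, so that $\partial u = -\lambda \cup s$. Then $u \cup s' - \lambda \cup \Upsilon$ is a 2-cocycle with values in $\fo/\fa(1)$, and its local invariants sum to zero. At a prime of $S$ we have $\lambda = 0$, and $u$ and $s'$ satisfy orthogonal conditions. So the invariant there is zero.

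 At $\ell_i$ we have $s = \partial w$ with $w = (\sigma_i-1)^{-1}s(\sigma_i)$, so $u - \lambda \cup w$ is a local cocycle. Since $s'$ is a local coboundary, our class equals $-\lambda \cup (\Upsilon - w \cup s')$. The second factor is an unramified cocycle with value $\Xi(\sigma_i)(s,s')$ at $\sigma_i$, and $\lambda_j$ is unramified at $\ell_i$ for $j \ne i$. Hence the invariant is $-t_i\,\Xi(\sigma_i)(s,s')$.
\end{proof}

\subsection{The bound}

By Lemma \ref{lem:W}(i), $R\Gamma(\Qp, \bU^+/\bU^{++})_P$ is a free module of rank one placed in degree 1. So $\ord_P(\loc {}_cz_1)$ is defined.

\begin{proposition}\label{prop:bound}
 Suppose that $\ord_P(\loc {}_cz_1)$ is finite. Then $C^{++}$ has torsion cohomology, and
 \[ \ord_P \det C^{++} \le \ord_P(\loc {}_cz_1) - \ord_P \vartheta_c - a. \]
\end{proposition}

\begin{proof}
 Take $n = \infty$ in Case I, and $n$ large in Case II. Choose $\tau_1,\dots,\tau_r \in H_n$, with $r \ge 1$, such that the $\Xi(\tau_i)$ span for both values of $\bullet$. Let $\cR = \Lambda_P[[X_1,\dots,X_r]]$, with maximal ideal $\fn$, and put $\fn^\infty = 0$.

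 \emph{Step 1: a deformation.} We construct an exact triangle of perfect complexes over $\cR/\fn^n$,
 \[ \cC^{++} \to \cC^+ \xrightarrow{\ \loc\ } (\cR/\fn^n)[-1], \]
 and a class $z \in H^1(\cC^+)$, with two properties.
 \begin{enumerate}[(a)]
  \item Setting $X = 0$ recovers, modulo $P^n$, the corresponding triangle for $C_P^\bullet$ and a unit multiple of ${}_cz_1$.
  \item For $t \in \bar\kappa^r$, let $B_t: H^1(\cC^\bullet \otimes \bar\kappa) \to H^2(\cC^\bullet \otimes \bar\kappa)$ be the connecting map for the deformation $X_i = t_i\epsilon$. Then the rank of $B_t$ is at least that of $\sum t_i\,\Xi(\tau_i)$.
 \end{enumerate}

 In Case II the group $H_n$ is open, and spanning is an open condition. By Chebotarev's theorem we may assume that the $\tau_i$ are the Frobenius elements of a set $Q$. Since $p \in \fn$, the ring $\cR/\fn^n$ is a $\Lambda_Q$-algebra, and we take the base change of $C_Q^\bullet$ and ${}_cz_Q$. The cone \eqref{eq:cone} is acyclic at $P$, and the Euler factors in (E2) are prime to $\varpi$. This gives (a). Lemma \ref{lem:recip} applies to every non-zero $\fa$, so $\ker B_t$ lies in the left kernel of $\sum t_i\,\Xi(\tau_i)$. This gives (b).

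 In Case I, choose for each finite $j$ a set $Q_j$ whose Frobenius elements lie in $H_j$ and tend to the $\tau_i$. Choose also $c_j > 1$ congruent to 1 modulo $6NN_gp^j\ell_2\cdots\ell_r$, with $\lambda_1(c_j) = 1$. The cohomology of $C_{Q_j}^\bullet \otimes \bk$ has bounded dimension, so these complexes have minimal free models of bounded rank. Consider the following data:
 \begin{itemize}
  \item the differentials, the localisation triangle and the inflation maps;
  \item cocycles representing ${}_cz_{Q_j}$ and ${}_{c_j}z_{Q_j}$;
  \item homotopies expressing their compatibilities, including (E2) and (E3), and showing that the cone \eqref{eq:cone} is killed by $\prod_i \det(\sigma_i - 1 \mid \bU(-1))$.
 \end{itemize}
 These are given by finitely many matrices of bounded size. Lift their entries to the compact ring $\Lambda[[X_1,\dots,X_r]]$ and pass to a convergent subsequence. The limit is a system of the same kind over this ring. Modulo any open ideal, it agrees with the $j$-th system for all large $j$. We take its base change to $\cR$.

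 The limits of the Euler factors and of the determinants above are non-zero constants, and so are units at $P$. This gives (a). If $B_ts = 0$, then after scaling $t$ and $s$ the class $s$ lifts over $\fo[\epsilon]$. So for each $\fa$, Lemma \ref{lem:recip} applies to $Q_j$ for all large $j$, and (b) follows by continuity of $\Xi$. Finally, $\vartheta_{c_j}$ tends to a unit multiple of $X_1$. So in Case I we also have
 \begin{equation}\label{eq:c}
  X_1z = \vartheta_c z' \quad\text{for some } z' \in H^1(\cC^+).
 \end{equation}

 \emph{Step 2: linear algebra.} A minimal model of $\cC^+$ is given by a $b \times (b+1)$ matrix $A$, which we lift to a matrix with entries in $\fn$. Let $\mathbf{m}$ be its vector of signed maximal minors, so that $A\mathbf{m} = 0$. The linear part of $A$ modulo $P$, evaluated at $X = t$, is $B_t$.

 The map $t \mapsto \sum t_i\,\Xi(\tau_i)$ is surjective. So by (b), the rank of $B_t$ is $b$ outside a set of codimension at least 2. The maximal minors of the linear part of $A$ are therefore coprime in the polynomial ring $\operatorname{gr}_\fn \cR$, and the vector which they form generates its kernel. Now $Az \equiv 0 \bmod \fn^n$. Subtracting multiples of $\mathbf{m}$ to cancel successive leading forms of $z$, we obtain
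 \[ z \equiv h\,\mathbf{m} \bmod \fn^{n-1} \quad\text{for some } h \in \cR. \]
 In Case I this is an equality, by Krull's intersection theorem.

 The complex $\cC^{++}$ is given by $A$ with one more row, representing $\loc$. Let $\Delta$ be the determinant of this square matrix. Then
 \begin{equation}\label{eq:h}
  \loc z \equiv \pm h\Delta \bmod \fn^{n-1}.
 \end{equation}
 Set $X = 0$. For $n$ large we find that $\Delta(0) \ne 0$ and
 \[ \ord_P(\loc {}_cz_1) = \ord_P h(0) + \ord_P \det C^{++}. \]

 \emph{Step 3: divisibility of $h$.} In Case I we also have $z' = h'\mathbf{m}$, so \eqref{eq:c} gives $X_1h = \vartheta_ch'$. Since $X_1 \nmid \vartheta_c$, it follows that $\vartheta_c \mid h$, as required.

 In Case II, $\vartheta_c$ is a unit at $P$, and we must show that $\varpi^a \mid h(0)$. The class $z$ comes from $T$, so $\varpi^a$ divides $\loc z$ by \eqref{eq:U}. By \eqref{eq:h}, $h\Delta \in (\varpi^a) + (X)^{n-1-a}$. By (b) for $\cC^{++}$, the reduction of $\Delta$ modulo $\varpi$ has order exactly $b' = \dim \Sel^{++}$ in the $X_i$. If $a > 0$, we deduce that $h \in \varpi h_1 + (X)^{n-1-a-b'}$ for some $h_1$, and that $h_1\Delta \in (\varpi^{a-1}) + (X)^{n-1-a-b'}$. Repeating this $a$ times proves the claim, once $n > 1 + a + ab'$.
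\end{proof}

\begin{corollary}\label{cor:bound}\mbox{}
 \begin{enumerate}[(i)]
  \item If $g$ is as in Case I and $L_p(f,g) \ne 0$ on $\Lambda$, then $\det C(U,U^{++})$ divides $L_p(f,g)$ in $\Lambda[1/p]$.
  \item Under {\upshape (H)}, on an even component, $\ord_{(\varpi)} \Lalg(\Sym^2 f \otimes \psi) \le \ord_{(\varpi)} \big(d \cdot L_p(\Sym^2 f \otimes \psi)\big)$.
 \end{enumerate}
\end{corollary}

\begin{proof}
 Part (i) follows from Proposition \ref{prop:bound} and (E4). For (ii), the module $H^1(G_S,\bT')$ is torsion on an even component, so the projection to $T$ does not change $\loc {}_cz_1$ at $(\varpi)$. By (E4) and \eqref{eq:U}, the right-hand side in Proposition \ref{prop:bound} is at most $\ord_{(\varpi)}(d\,L_p(f,g))$. In (L4), both $R$ and the Kubota--Leopoldt function are prime to $\varpi$, the latter by \cite{FW}. Finally, $C(T,\sF^2T)$ and $C^{++}$ agree at $(\varpi)$. Indeed they have the same submodule at $p$, and $(\bU/\bT)_{(\varpi)}$ is filtered by copies of $W_1$, to which (R2) applies.
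\end{proof}

\subsection{Removing the unwanted factors}\label{ss:junk}

\begin{proposition}\label{prop:R}
 With $R$ as in {\upshape (L4)}, $\Lalg(\Sym^2 f \otimes \psi)$ divides $R \cdot L_p(\Sym^2 f \otimes \psi)$ in $\Lambda[1/p]$.
\end{proposition}

\begin{proof}
 Let $g$ be attached to $f \otimes \psi$. Its Hida family is \'etale over weight space at $g$. So for large $j$ there are ordinary newforms $g_j$ over $\cO$, of level $N_g$ and weight $k + (p-1)p^j$, tending to $g$. In suitable bases the representations $T_{g_j}$, with their filtrations, tend to $T_g$. For large $j$, the form $g_j$ is not CM and $L_p(f,g_j) \ne 0$, since both conditions are open. Put $U_j = T_f \otimes T_{g_j}(1)$ and $U = T_f \otimes T_g(1)$. Corollary \ref{cor:bound}(i) gives
 \begin{equation}\label{eq:j}
  \det C^\Sigma(U_j,U_j^{++}) \ \Big|\ L_p(f,g_j) \prod_{q \in \Sigma} E_q(U_j) \quad\text{in } \Lambda[1/p].
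 \end{equation}

 After passing to a subsequence, the inertia coinvariants of $U_j[1/p]$ at $q$ converge in a Grassmannian to an unramified quotient of $U[1/p]$. So the Euler factors tend to a divisor of $E_q(U)$. Likewise, minimal models of the complexes in \eqref{eq:j} converge to one of $C^\Sigma(U,U^{++})$, which has torsion cohomology by Proposition \ref{prop:alg}. Their determinants are thus ratios of products of minors, and these minors have non-zero limits.

 Divisibility in $\Lambda[1/p]$ passes to such limits. Indeed, suppose that $u_j \to u \ne 0$ and $w_j \to w$ in $\Lambda$, and that $u_j \mid w_j$ in $\Lambda[1/p]$. Let $\mu = \ord_{(\varpi)} u$. For large $j$ we have $\ord_{(\varpi)} u_j \le \mu$, so $u_j \mid \varpi^\mu w_j$ in $\Lambda$. By compactness $u \mid \varpi^\mu w$.

 We conclude that $\det C(U,U^{++})$ divides $L_p(f,g)$ in $\Lambda[1/p]$. Now apply Proposition \ref{prop:alg}(ii) and (L4), and cancel the Kubota--Leopoldt function.
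\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
 We compare orders of vanishing at a character $x$. Both sides satisfy the functional equation, so we may replace $x$ by $2k-1-x$. We may therefore assume that neither $x - (k-1)$ nor $x - (k-2)$ has finite order.

 Suppose that $x(q)$ is a reciprocal root $\gamma$ of the true Euler factor of $f \otimes f \otimes \psi$ at some $q \in \Sigma$. Then $\gamma$ is not $q^{k-1}$ or $q^{k-2}$ times a root of unity. This excludes the cases where $f$ is special or supercuspidal at $q$. So the local parameter of $f$ is a sum $\chi_1 \oplus \chi_2$, and $\gamma$ does not come from $\chi_1\chi_2\psi$. After relabelling, $\chi_1^2\psi$ is unramified with Frobenius eigenvalue $\gamma$. This root is simple, since otherwise $\gamma^2$ would be $q^{2k-2}$ times a root of unity.

 Choose a Dirichlet character $\eta$, unramified outside $\Sigma$, such that $\chi_1\eta$ is unramified at each such $q$. Replace $(f,\psi)$ by $(f \otimes \eta, \psi\eta^{-2})$. This changes the two $p$-adic $L$-functions only by units of $\Lambda[1/p]$. Now $\chi_1$ and $\chi_1\psi$ are both unramified, so $\gamma$ occurs in the Euler factor of (L3). Hence $R(x) \ne 0$, and Proposition \ref{prop:R} gives the required inequality.
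\end{proof}

Together with Corollary \ref{cor:bound}(ii), this proves the following.

\begin{corollary}\label{cor:upper}
 Under {\upshape (H)}, $\Lalg(\Sym^2 f \otimes \psi)$ divides $d \cdot L_p(\Sym^2 f \otimes \psi)$ in every even component $\Lambda$.
\end{corollary}

\section{Twisted L-values modulo p}\label{s:modp}

In this section $\bar\rho$ is absolutely irreducible.

\subsection{Modular symbols}

For $x \in \mathbf{P}^1(\QQ)$ put $\Phi^\pm(x) = \delta^\pm(\{x,\infty\})(Y^{k-2}) \bmod \varpi$, with the signs labelled so that $\Phi^\pm(-x) = \pm\Phi^\pm(x)$. Let $\Phi$ be either of these functions. It is invariant under $\Gamma_1(Np)$ up to additive constants, and satisfies
\begin{equation}\label{eq:hecke}
 \sum_{j \bmod \ell} \Phi\big(\tfrac{x+j}{\ell}\big) + \varepsilon(\ell)\ell^{k-2}\Phi(\ell x) = a_\ell(f)\Phi(x) \quad (\ell \ne p), \qquad \sum_{j \bmod p} \Phi\big(\tfrac{x+j}{p}\big) = \alpha\Phi(x).
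\end{equation}
It is non-zero, because the $U_p$-relation expresses $\alpha\,\delta^\pm(\{x,\infty\})(P) \bmod \varpi$, for any $P$, as a linear combination of the $\Phi^\pm(\frac{x+j}p)$.

Let $\cV$ be the $\bar\bk$-span of the $\GL_2^+(\QQ)$-translates of $\Phi^+$ and $\Phi^-$, in the space of functions on $\mathbf{P}^1(\QQ)$ modulo constants. We normalise representatives to vanish at $\infty$. The following is a form of Ihara's lemma.

\begin{lemma}\label{lem:ihara}
 Let $\Psi \in \cV$ be non-zero.
 \begin{enumerate}[(i)]
  \item $\Psi$ is not constant on any orbit of a congruence subgroup.
  \item For any prime $\ell$, the stabiliser of $\Psi$ in $\SL_2(\ZZ[1/\ell])$ is $\ell$-adically bounded.
 \end{enumerate}
\end{lemma}

\begin{proof}
 (i) Let $M$ be sufficiently divisible. For $\gamma \in \Gamma(M)$ the difference $\Psi(\gamma x) - \Psi(x)$ is independent of $x$. So if $\Psi$ is constant on one orbit, it is a $\Gamma(M)$-invariant function. For a prime $q \equiv 1 \bmod M$, define $T_q$ using coset representatives congruent to 1 modulo $M$. They fix the cusps of $\Gamma(M)$, so $T_q\Psi = (q+1)\Psi = 2\Psi$. But $T_q$ commutes with the finitely many translations involved in $\Psi$, so $T_q\Psi = a_q(f)\Psi$. Thus $\bar\rho$ has trace 2 and determinant 1 on $G_{\QQ(\mu_M)}$, contradicting its absolute irreducibility.

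 (ii) The stabiliser $G$ contains some $\Gamma(M)$. By strong approximation, it is the intersection of $\SL_2(\ZZ[1/\ell])$ with an open subgroup of $\SL_2(\QQ_\ell) \times \prod_{q \ne \ell} \SL_2(\ZZ_q)$. An open unbounded subgroup of $\SL_2(\QQ_\ell)$ is the whole group, so if $G$ is unbounded it has finite index. It is then finitely generated, and the homomorphism $\gamma \mapsto \Psi(\gamma x) - \Psi(x)$ on $G$ has finite image. By the congruence subgroup property for $\SL_2(\ZZ[1/\ell])$ \cite{Ser}, it vanishes on a congruence subgroup. This contradicts (i).
\end{proof}

Let $m$ be prime to $3p$. Let $\theta_0$ be the reduction of a primitive character modulo $m$, and let $\theta_p$ be any character $(\ZZ/p)^\times \to \bar\bk^\times$. For $t \ge 1$ and $\zeta \in \mu_{3^t}(\bar\bk)$, put
\begin{equation}\label{eq:Psi}
 \Psi_0(x) = \sum_{b \in (\ZZ/m)^\times} \sum_{b' \in (\ZZ/p)^\times} \theta_0(b)\theta_p(b')\,\Phi\big(x + \tfrac bm + \tfrac{b'}p\big), \qquad \Psi_\zeta(x) = \sum_{j \bmod 3^t} \zeta^j\,\Psi_0\big(x + \tfrac j{3^t}\big).
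\end{equation}

\begin{lemma}\label{lem:twist}
 We have $\Psi_\zeta \ne 0$ for some primitive $3^t$-th root of unity $\zeta$.
\end{lemma}

\begin{proof}
 For $\ell \mid 3m$ and $\Psi$ of period 1, put $(e_\ell\Psi)(x) = \Psi(x) - \frac1\ell\sum_{j \bmod \ell}\Psi(x + \frac j\ell)$. Suppose that $\Psi \in \cV$ satisfies \eqref{eq:hecke} at $\ell$ and that $e_\ell\Psi = 0$. Then $\Psi$ has period $1/\ell$, so $\ell\Psi(x/\ell)$ is a linear combination of $\Psi(x)$ and $\Psi(\ell x)$. By induction $\Psi$ has period $\ell^{-j}$ for all $j$, and so $\Psi = 0$ by Lemma \ref{lem:ihara}(ii). Since $e_\ell$ preserves the relations \eqref{eq:hecke} at other primes, we conclude that $\prod_{\ell \mid 3m} e_\ell \cdot \Phi \ne 0$.

 Decompose $\Phi$ under translation by $\frac1{3^tm}\ZZ/\ZZ$. We have just shown that the component $\Phi_{\fe'}$ is non-zero for some faithful character $\fe'$. For $\fe = \fe'^{\,p}$, the relation at $p$ gives
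 \[ \sum_{j \bmod p} \Phi_\fe\big(x + \tfrac jp\big) = \alpha\,\Phi_{\fe'}(px) \ne 0. \]
 Every non-zero element of $\bar\bk[\ZZ/p]$ divides the norm element, so the sum over $b'$ does not kill $\Phi_\fe$. The sum over $b$ multiplies $\Phi_\fe$ by a Gauss sum, which is a $p$-adic unit. For a suitable primitive $\zeta$, the sum over $j$ multiplies it by $3^t$.
\end{proof}

\subsection{Denominators which are powers of 3}

\begin{proposition}\label{prop:3}
 Fix $t \ge 1$ and finitely many pairs $(\Psi,a_0)$, with $\Psi \in \cV$ non-zero and $a_0$ an integer prime to 3. For infinitely many $n$ the following holds: for each pair, there is an integer $a \equiv a_0 \bmod 3^t$ with $\Psi(a/3^n) \ne 0$.
\end{proposition}

\begin{proof}
 Choose $M = 3^sM'$, with $s \ge t$ and $3 \nmid M'$, such that $\Gamma(M)$ fixes each $\Psi$ in $\cV$. For each pair choose $\sigma_0 \in \SL_2(\ZZ)$ congruent to $\smat0{-1}10$ modulo $M'$ and to $\smat{a_0}00{a_0^{-1}}$ modulo $3^s$. Let $u \ge 3^s$ be a power of 3 with $u \equiv 1 \bmod M'$. By Lemma \ref{lem:ihara}(ii), we may take $u$ so large that $\sigma_0\smat0{-u}{1/u}0$ does not fix $\Psi$, for each pair. Then $w \mapsto \Psi(w) - \Psi(\sigma_0(-u^2/w))$ is a non-zero element of $\cV$. Put $w = -uz$. By Lemma \ref{lem:ihara}(i), there is $z = y/x \equiv a_0 \bmod 3^s$, with $x$ and $y$ integers prime to 3, such that
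 \begin{equation}\label{eq:nonzero}
  \Psi(-uz) - \Psi(\sigma_0(u/z)) + \Psi(\sigma_0\infty) \ne 0.
 \end{equation}

 There are infinitely many $n \ge s$ such that $c = 3^n$ satisfies $cu \equiv 1 \bmod M'xy$ for all the pairs. For such $n$ consider
 \[ \sigma = \begin{pmatrix} z(1-cu) & u(cu-2) \\ c & (1-cu)/z \end{pmatrix}. \]
 This matrix lies in $\SL_2(\ZZ)$, is congruent to $\sigma_0$ modulo $M$, and sends $u/z$ to $-uz$. Therefore
 \[ \Psi(\sigma\infty) - \Psi(-uz) = \Psi(\sigma_0\infty) - \Psi(\sigma_0(u/z)). \]
 So $\Psi(\sigma\infty)$ is the quantity \eqref{eq:nonzero}, and we may take $a = z(1-cu)$.
\end{proof}

\begin{proposition}\label{prop:unit}
 Let $\Theta$ be a finite set of even Dirichlet characters. For infinitely many $n$, every character $\xi$ of conductor $3^n$ has the following property. Let $\theta$ be the product of an element of $\Theta$ and a character of $p$-power order and conductor. Then $L^\Sigma(f \otimes \theta\xi, k-1) \ne 0$. If the conductor of $\theta$ has $p$-part $p^r$ with $r \ge 2$, then moreover
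 \[ p^{r(k-3/2)}\,\Gamma(k-1)\,\pi^{1-k}\, L^\Sigma(f \otimes \theta\xi, k-1) \sim \Omega^\pm, \qquad \pm = (-1)^k\xi(-1). \]
\end{proposition}

\begin{proof}
 For large $n$ the conductor of $\theta\xi$ is $3^nmp^r$, with $m$ prime to $3p$ and lying in a finite set. Put $c = 3^nmp^{\max(r,1)}$ and
 \[ I = \frac1{\Omega^\pm}\sum_{b \in (\ZZ/c)^\times} (\theta\xi)^{-1}(b) \int_{b/c}^{i\infty} f_\alpha(z)\,(cz-b)^{k-2}\,dz. \]
 By the Mellin transform, $I$ is a multiple of $L(f \otimes \theta\xi, k-1)$. For $r \ge 1$ the multiplier is
 \[ c^{k-2}\, G\big((\theta\xi)^{-1}\big)\, \Gamma(k-1)\,(i/2\pi)^{k-1}/\Omega^\pm, \]
 and for $r \ge 2$ the Gauss sum is $\sim p^{r/2}$. The Euler factors at $\Sigma$ are units for large $n$. Indeed the factor at 3 is trivial, and for $q \ne 3$ the order of $\xi(q)$ in $\bar\bk^\times$ tends to infinity. So it suffices to make $I$ a unit.

 Only $\delta^\pm$ contributes to $I$, and $(cX - bY)^{k-2} \equiv (-bY)^{k-2} \bmod p$. The reduction of $\theta\xi$ is defined modulo $3^nmp$. Using the relation \eqref{eq:hecke} at $p$ and partial fractions, we see that $I$ reduces to a non-zero multiple of
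 \[ J = \sum_{a \in (\ZZ/3^n)^\times} \xi'(a)\,\Psi_0(a/3^n). \]
 Here $\xi'$ is primitive modulo $3^n$, the summand is even in $a$, and $\Psi_0$ is one of finitely many functions \eqref{eq:Psi}. Let $\bk_0$ be a finite field containing $\mu_3$ and all values of these functions, and let $3^t$ be the order of $\mu_{3^\infty}(\bk_0)$. For each $\Psi_0$ choose $\zeta_0$ by Lemma \ref{lem:twist}. Take $n \ge 2t$ as in Proposition \ref{prop:3}, for all the pairs $(\Psi_{\zeta_0},a_0)$ with $a_0$ running over representatives of $(\ZZ/3^t)^\times$.

 Suppose that $J = 0$, and let $a_1$ be prime to 3. By evenness we may restrict the sum to $a \equiv a_1 \bmod 3$. Divide by $\xi'(a_1)$ and take the trace to $\bk_0$. The degree of the extension is a power of 3, and a root of unity of 3-power order outside $\bk_0$ has trace zero. So only the terms $a = a_1 + 3^{n-t}j$ survive. Writing $\zeta = \xi'(1 + 3^{n-t})$, which is a primitive $3^t$-th root of unity, we obtain
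 \[ \Psi_{\zeta^{1/a_1}}(a_1/3^n) = 0. \]
 Taking $a_1$ in the class $a_0$ for which $\zeta^{1/a_0} = \zeta_0$ contradicts the choice of $n$.
\end{proof}

\section{Bounding the Selmer group from below}\label{s:lower}

\subsection{Setup}

Assume (H). Let $F$ be a totally real abelian number field, at most tamely ramified at $p$. Let $F_n$ be the $n$-th layer of its cyclotomic $\Zp$-extension $F_\infty$, and let $\Theta_n$ be the character group of $\Gal(F_n/\QQ)$. The primes above $p$ are totally ramified in $F_\infty/F$. The restriction of $\bar\rho$ to $G_{F_\infty}$ is absolutely irreducible, since otherwise $\ad^0\bar\rho$ would contain an even character, contrary to (H). The notation $O(1)$ refers to $n \to \infty$.

Apply Proposition \ref{prop:unit} to $\Theta_0$, and fix an even character $\xi_1$ and an odd character $\xi_2$ with the property stated there. We take their conductors to be distinct and large, so that $\xi_1\theta$, $\xi_2\theta$ and $\varepsilon\xi_1\xi_2\theta$ are ramified at 3 for all $\theta \in \bigcup_n\Theta_n$.

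Let $\bff$ be the base change to $F_n$ of the complex conjugate of $f$. Let $M$ be a sufficiently high power of $\prod_{q \in \Sigma} q$. Consider the $\cO$-algebra generated by the Hecke operators $T(\fq)$, for $\fq \nmid M$, acting on the Hilbert cusp forms of parallel weight $k$ and level $M$ with the central character of $\bff$. It is reduced, and finite and flat over $\cO$. Let $\bh_n$ be its local factor at $\bff$, and let $\lambda: \bh_n \to \cO$ be the character of $\bff$, with kernel $I$. Let $\eta_n$ generate $\lambda(\operatorname{Ann} I)$.

For $\theta \in \Theta_n$ whose conductor has $p$-part $p^r$, put
\[ \mathscr{L}(\theta) = d\, p^{rk}\, \frac{\Gamma(k)\,L^\Sigma(\Sym^2 f \otimes \varepsilon^{-1}\theta, k)}{\pi^{k+1}\langle f,f\rangle} \ne 0. \]

\subsection{A Rankin--Selberg computation}

\begin{proposition}\label{prop:eta}
 We have $v(\eta_n) \ge \sum_{\theta \in \Theta_n \smallsetminus \Theta_0} v(\mathscr{L}(\theta)) + O(1)$.
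\end{proposition}

\begin{proof}
 We compute the coefficient of $\bff$ in a product of two Eisenstein series, following Shimura \cite{Shi}. Since $p$ divides the discriminant $D$ of $F_n$, we must keep track of its exact power.

 \emph{Conventions.} Let $\fd$ be the different of $F_n$, let $\mathbf{A}$ be its ad\`ele ring, and let $m = [F_n:\QQ]$. We use the standard additive character $\mathbf{e}$ and self-dual additive measures, and give each group of local units volume 1. The level groups are formed inside the order $\smat{\cO_{F_n}}{\fd^{-1}}{\fd}{\cO_{F_n}}$, with lower left entry in $M\fd$. A holomorphic form $h$ of weight $l$ then has coefficients $C(\fm,h)$, indexed by integral ideals, such that
 \[ h\smat yx01 = |y|^{l/2}\Big( C_0(y,h) + \sum_{b \gg 0} C(by,h)\, e^{-2\pi\operatorname{Tr}(by_\infty)}\,\mathbf{e}(bx) \Big) \qquad (y_\infty \gg 0). \]
 Call $h$ \emph{integral} if all the $C_0(y,h)$ and $C(\fm,h)$ have valuation $\ge 0$. A product of integral forms is integral, and Hecke operators preserve the integrality of the $C(\fm,h)$.

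 \emph{Eisenstein series.} Let $\mathsf{E}_1$ be the weight one Eisenstein series attached to $\xi_1 \circ \Nm$ and $\xi_2 \circ \Nm$ \cite[Proposition 3.4]{Shi}. Both characters are ramified, so $C_0 = 0$ and $\mathsf{E}_1$ is integral.

 For $j \ge 0$, let $\omega$ be a finite order Hecke character of modulus $M$, with sign $(-1)^j$ at each real place. Define a Schwartz function $\phi$ on $\mathbf{A}^2$ by
 \[ \phi_w(x,y) = \begin{cases} 1_{\fd_w}(x)\,1_{\cO_w}(y) & w \nmid M\infty, \\ 1_{M\fd_w}(x)\,1_{\cO_w^\times}(y)\,\omega_w^{-1}(y) & w \mid M, \\ (y - ix)^j e^{-\pi(x^2+y^2)} & w \mid \infty. \end{cases} \]
 Let $\mathsf{E}(s;j,\omega)$ be the Eisenstein series formed from the section
 \[ g \mapsto |\det g|^s \int_{\mathbf{A}^\times} \phi((0,t)g)\,|t|^{2s}\omega(t)\,d^\times t. \]
 On the maximal compact subgroup, the finite part of this section is supported on the level group. Its value at 1 is $L^\Sigma(\omega,2s)\big(\Gamma(s + \frac j2)\pi^{-s-j/2}\big)^m$. The Whittaker function of the Eisenstein series at $\smat y001$ is
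 \[ |y|^s \int_{\mathbf{A}^\times} \tilde\phi(ty,t^{-1})\,|t|^{2s-1}\omega(t)\,d^\times t, \]
 where $\tilde\phi$ is the Fourier transform in the second variable.

 Take $j = k-1$ and $s = j/2$. Choose $\omega = (\varepsilon\xi_1\xi_2)^{\pm1} \circ \Nm$ so that the product with $\mathsf{E}_1$ has the central character of $\bff$. As $\omega$ is ramified, $\tilde\phi(\cdot,0) = 0$, so the intertwined part of the constant term vanishes. Up to roots of unity, the local Whittaker factors are as follows.
 \begin{itemize}
  \item At a real place the factor is $2^jy^{j/2}e^{-2\pi y}$ for $y > 0$, and zero for $y < 0$.
  \item At $w \nmid M\infty$ it is $\Nm\fd_w^{1/2-j}\,|y|_w^{j/2}\sum_{\fr \mid y}\omega^{-1}(\fr)\Nm\fr^{j-1}$.
  \item At $w \mid M$ it is $|y|_w^{j/2}$ times a finite sum of roots of unity multiplied by powers of $\Nm w^{1/2}$.
 \end{itemize}
 So $\mathsf{E}_{k-1} = D^{k-3/2}\,\mathsf{E}(\frac{k-1}2; k-1, \omega)$ is holomorphic, with integral non-constant coefficients. Its constant term is $D^{j-1/2}(\Gamma(j)\pi^{-j})^mL^\Sigma(\omega,j)$. By the functional equation, this is a $p$-integral multiple of a product of generalised Bernoulli numbers $B_{j,\chi}/j$. These are $p$-integral, because each $\chi$ has conductor divisible by 3. Thus $h = \mathsf{E}_1\mathsf{E}_{k-1}$ is integral.

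 We also need $\mathsf{E}(s;0,1)$. By Poisson summation, its residue at $s = 1$ is $\frac12\operatorname{vol}(F_n^\times\backslash\mathbf{A}^1)\int\phi$. The volume is $D^{1/2}\operatorname{Res}_{s=1}\zeta_{F_n}$, and $\int\phi = D^{-2}M^{-m}\prod_{w \mid M}(1 - \Nm w^{-1})$. Hence
 \begin{equation}\label{eq:res}
  \operatorname{Res}_{s=1}\mathsf{E}(s;0,1) \sim D^{-3/2}\operatorname{Res}_{s=1}\zeta^\Sigma_{F_n}(s).
 \end{equation}

 \emph{Unfolding.} Let $\bff^\Sigma$ be the form of level $M$ obtained from $\bff$ by deleting the coefficients at ideals not prime to $M$. Let $h'$ be a form of weight $l = k - j$ and level $M$, with the appropriate character. With Petersson products linear in the first variable,
 \begin{multline}\label{eq:unfold}
  \big\langle h'\,\mathsf{E}(s;j,\omega), \bff^\Sigma \big\rangle = \mathrm{c}_M\, L^\Sigma(\omega,2s) \Big(\frac{\Gamma(s + \frac j2)\,\Gamma(u)}{\pi^{s+j/2}(4\pi)^u}\Big)^m \sum_{(\fm,M)=1} \frac{\overline{C(\fm,\bff)}\,C(\fm,h')}{\Nm\fm^u}, \\ u = s - 1 + \tfrac{k+l}2.
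 \end{multline}
 The constant $\mathrm{c}_M$ depends only on the level group and the Haar measure.

 First take $j = 0$ and $h'$ in the Hecke eigenspace of $\bff$. The sum is then $C(1,h')$ times $\zeta^\Sigma_{F_n}(s)L^\Sigma(\ad^0\bff,s)/\zeta^\Sigma_{F_n}(2s)$. Taking residues shows that $\langle h',\bff^\Sigma\rangle = C(1,h')\langle\bff^\Sigma,\bff^\Sigma\rangle$. By \eqref{eq:res} it also shows that
 \[ \langle\bff^\Sigma,\bff^\Sigma\rangle \sim \mathrm{c}_M\,D^{3/2}\big(\Gamma(k)\pi^{-k-1}\big)^m L^\Sigma(\ad^0\bff,1). \]
 So the first coefficient of the projection of $h$ to the eigenspace of $\bff$ is $r_n = \langle h,\bff^\Sigma\rangle/\langle\bff^\Sigma,\bff^\Sigma\rangle$. Now apply \eqref{eq:unfold} with $h' = \mathsf{E}_1$ and $u = k-1$, and factor the $L$-functions over $\Theta_n$. We obtain
 \[ r_n \sim D^{k-3} \prod_{\theta \in \Theta_n} \frac{\Gamma(k-1)^2\,\pi^{2-2k}\,L^\Sigma(f \otimes \theta\xi_1,k-1)\,L^\Sigma(f \otimes \theta\xi_2,k-1)}{\Gamma(k)\,\pi^{-k-1}\,L^\Sigma(\Sym^2f \otimes \varepsilon^{-1}\theta,k)}. \]
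 The discriminant $D$ is the product of the conductors of the $\theta$. The terms with $\theta \in \Theta_0$ are non-zero and independent of $n$. To the others we apply Proposition \ref{prop:unit}. Since $(k-3) - 2(k - \frac32) = -k$, we get
 \[ -v(r_n) = \sum_{\theta \in \Theta_n \smallsetminus \Theta_0} v\Big(\mathscr{L}(\theta)\cdot\frac{\langle f,f\rangle}{d\,\Omega^+\Omega^-}\Big) + O(1) \ \ge \sum_{\theta \in \Theta_n \smallsetminus \Theta_0} v(\mathscr{L}(\theta)) + O(1), \]
 where the inequality is Lemma \ref{lem:period}.

 \emph{Conclusion.} As $\bar\rho|_{G_{F_n}}$ is absolutely irreducible, there is a prime $\fq$, trivial in the narrow ray class group modulo $Mp$, with $C(\fq,\bff) \not\equiv 2 \bmod \varpi$. The operator $t_0 = T(\fq) - 1 - \Nm\fq^{k-1}$ kills all Eisenstein series of level $M$, and acts on $\bff$ by a unit. Choose $t \in \operatorname{Ann} I$ with $\lambda(t) = \eta_n$. On cusp forms, $t$ is $\eta_n$ times the projection to the eigenspace of $\bff$. So $\eta_nr_n \sim C(1,tt_0h)$, which is integral.
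\end{proof}

\subsection{From congruences to Selmer classes}

The next result is a variant of the inequality between congruence ideals and cotangent spaces in \cite{Wil95}. The ordinary lines need not be defined over $\bh_n$, so we adjoin a generator for each of them. For another use of Fitting ideals in a non-distinguished setting, see \cite{DKSW}.

\begin{proposition}\label{prop:sel}
 We have $\length_\cO \Sel(F_n) \ge v(\eta_n) + O(1)$.
\end{proposition}

\begin{proof}
 By residual irreducibility, the Galois representations of the eigenforms glue to a representation $\rho_n: G_{F_n,S} \to \GL_2(\bh_n)$ \cite{Car}. Its determinant is $\cO$-valued, and $\rho = \lambda \circ \rho_n$ is a twist of $T_f$.

 For $w \mid p$, let $\alpha_w \in \bh_n$ be the unit root of the Hecke polynomial, and let $\chi_w$ be the unramified character of $G_w$ sending Frobenius to $\alpha_w$. Choose an $\cO$-basis whose first vector spans the ordinary line of $\rho$ at $w$. In this basis write
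 \[ \rho_n(\sigma) - \chi_w(\sigma) = \begin{pmatrix} a_1(\sigma) & a_2(\sigma) \\ c_1(\sigma) & c_2(\sigma) \end{pmatrix} \qquad (\sigma \in G_w), \]
 so that $c_i(\sigma) \in I$. Under any homomorphism $\lambda': \bh_n \to \overline{\QQ}_p$, the representation has $\chi_w$ as a quotient on $G_w$ \cite[Theorem 2]{Wil88}. So the columns of all these matrices then lie on a single line. Define
 \[ J = \Big(I \oplus \bigoplus_{w \mid p} \bh_n e_w\Big) \Big/ \big\langle\, c_i(\sigma) - a_i(\sigma)e_w \ :\ w \mid p,\ \sigma \in G_w,\ i = 1,2 \,\big\rangle. \]
 If $\lambda' \ne \lambda$, then $I \otimes_{\lambda'} \overline{\QQ}_p$ has dimension one, and the relations at each $w$ span a space of dimension at most one. So $J \otimes_{\lambda'} \overline{\QQ}_p \ne 0$, and $\lambda'$ kills the Fitting ideal of $J$. As $\bh_n$ is reduced, this Fitting ideal lies in $\operatorname{Ann} I$. Applying $\lambda$ gives
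 \[ \length_\cO(J \otimes_\lambda \cO) \ge v(\eta_n). \]

 An element of $\Hom_\cO(J \otimes_\lambda \cO, E/\cO)$ consists of a derivation $\partial: \bh_n \to E/\cO$ and elements $x_w \in E/\cO$ such that $\partial c_i(\sigma) = \lambda(a_i(\sigma))\,x_w$. Applying $\lambda + \epsilon\partial$ to $\rho_n$ gives a deformation of $\rho$ over $\cO \oplus \epsilon E/\cO$ with fixed determinant, and hence a class in $H^1(G_{F_n,S},\cA)$. The relations say that $G_w$ preserves the line spanned by $(1,\epsilon x_w)$, and acts on the quotient by an unramified character. So the class lies in $\Sel(F_n)$.

 It remains to bound the kernel of this map to $\Sel(F_n)$. Fix a Frobenius lift $\sigma_w \in G_{F_\infty}$ for each $w$; these are independent of $n$. The eigenvalues of $\rho(\sigma_w)$ are distinct, because their product is a root of unity and $\alpha$ is not. Let $\delta_w \ne 0$ be their difference.

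 If the class is zero, then $\partial$ kills all traces, and hence all $T(\fq)$ with $\fq \nmid p$. Since $\alpha_w$ is a root of the characteristic polynomial of $\rho_n(\sigma_w)$, we also get $\delta_w\,\partial\alpha_w = 0$. So there are boundedly many possibilities for $\partial$. If $\partial = 0$, the relation for $\sigma_w$ and $i = 1$ gives $\delta_wx_w = 0$. The kernel therefore has bounded length.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{ss:end}

By (L2) and Proposition \ref{prop:alg}(i), it suffices to treat even components. Let $\Gamma_1 = \Gal(F_\infty/F)$, with topological generator $\gamma$, and put $\Lambda = \cO[[\Gamma_1]]$. By \eqref{eq:ad}, the pairs consisting of a character $\psi$ and an even component correspond to the even Dirichlet characters $\theta$ of conductor not divisible by $p^2$. Under this correspondence $\bT$ becomes $\ad^0T_f \otimes \theta \otimes \Lambda$. Choose $F$ so that $\Theta_0$ contains the character of the given pair.

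For $\theta \in \Theta_0$, let $\mathscr{A}_\theta \in \Lambda$ generate $\det C^\Sigma(T,\sF^2T)$, and let $\mathscr{L}_\theta = d \cdot L_p^\Sigma(\Sym^2f \otimes \psi)$. The same Euler factors have been removed on both sides. So by Corollary \ref{cor:upper},
\[ \mathscr{L}_\theta = h_\theta\,\mathscr{A}_\theta \quad\text{with } h_\theta \in \Lambda. \]
We must show that $h = \prod_{\theta \in \Theta_0} h_\theta$ is a unit. Put $\mathscr{A} = \prod_{\theta \in \Theta_0}\mathscr{A}_\theta$.

\begin{lemma}
 The Pontryagin dual $Y$ of $\Sel(F_\infty)$ is torsion, and its characteristic ideal divides $\mathscr{A}$.
\end{lemma}

\begin{proof}
 Consider the complex $C^\Sigma$ for $\ad^0T_f \otimes \cO[\Gal(F/\QQ)]$, with local condition $\sF^2$. It is perfect over $\Lambda[\Gal(F/\QQ)]$. Its residual cohomology lies in degrees 1 and 2, and it has Euler characteristic zero on each local factor. So it is represented by a square matrix, whose determinant over $\Lambda$ is $\mathscr{A}$ up to a unit. Tensor it with the Pontryagin dual of $\Lambda$. By Shapiro's lemma, the result is the Selmer complex of $\cA$ over $F_\infty$. Its first cohomology group $\widetilde{H}$ therefore has dual with characteristic ideal $(\mathscr{A})$.

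 Let $\Sel^{\mathrm{str}} \subset \Sel(F_\infty)$ be the group defined with decomposition groups in place of inertia groups. Put $B = \bigoplus_{w \mid p}(\cA/\sF^2\cA)^{I_w}$. Since $H^0(F_\infty,\cA) = 0$, there are exact sequences
 \[ 0 \to B^{\Frob = 1} \to \widetilde{H} \to \Sel^{\mathrm{str}} \to 0, \qquad 0 \to \Sel^{\mathrm{str}} \to \Sel(F_\infty) \to B/(\Frob - 1)B. \]
 The module $B$ is cofinitely generated over $\cO$. So the duals of the kernel and cokernel of $\Frob - 1$ on it have the same characteristic ideal, and the lemma follows.
\end{proof}

Let $\nu_n = (\gamma^{p^n} - 1)/(\gamma - 1)$, and let $\chi$ run over the non-trivial characters of $\Gamma_1/\Gamma_1^{p^n}$. By (L1),
\[ \sum_\chi v\big((h\mathscr{A})(\chi)\big) = \sum_{\theta \in \Theta_n \smallsetminus \Theta_0} v(\mathscr{L}(\theta)) < \infty. \]
In particular $\mathscr{A}$ is prime to $\nu_n$.

On $\Sel(F_n)$, the element $\nu_n$ acts as corestriction to $F$ followed by restriction. Its image therefore has bounded length, by Proposition \ref{prop:NT}. Its kernel injects into the dual of $Y/\nu_nY$. By the structure theory of Iwasawa modules,
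\[ \length_\cO \Sel(F_n) \le \length_\cO(Y/\nu_nY) + O(1) \le \sum_\chi v(\mathscr{A}(\chi)) + O(1). \]
On the other hand, Propositions \ref{prop:eta} and \ref{prop:sel} give
\[ \length_\cO \Sel(F_n) \ge \sum_\chi v\big((h\mathscr{A})(\chi)\big) + O(1). \]
Hence $\sum_\chi v(h(\chi))$ is bounded as $n \to \infty$. In terms of the Iwasawa invariants of $h$, this sum is $\mu(h)\,p^n + \lambda(h)\,v(p)\,n + O(1)$. Both invariants therefore vanish, and $h$ is a unit. \qed

\subsection{Examples}

For a semistable elliptic curve over $\QQ$, the mod $p$ representation is surjective for $p \ge 11$, by a theorem of Mazur. So Theorem \ref{thm:A} applies to all twists of its symmetric square at every good ordinary prime $p \ge 11$.

In \cite[\S 6]{LZ}, Loeffler and Zerbes consider the eigenform of level 1 and weight 16, twisted by a cubic character of conductor 7, at the critical point 22. At their chosen primes above 67 and 439, they show that the Selmer group has order at most $p$. Granting their numerical evaluation of the $L$-value, Theorem \ref{thm:A} and their descent formula \cite[Proposition 3.6.2]{LZ} show that the orders are 67 and 1 respectively, as they predicted.

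\end{document}
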